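\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[noend]{algpseudocode}
\usepackage{algorithm}

\renewcommand{\paragraph}[1]{\medskip\par\noindent{\bf #1} }
\newcommand{\reminder}[2]{\medskip\par\noindent{\bf Reminder of Lemma~\ref{#1}.} \emph{#2}\par}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mbox{\sc opt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\drop}{\operatorname{drop}}
\newcommand{\leaf}{\operatorname{leaf}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\batch}{\mathcal{B}}

\title{A Nearly Linear-Time $(\ln 4+\eps)$-Approximation\\ Algorithm for Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm for Steiner tree in general graphs that, for any fixed $\eps>0$, finds a $(\ln 4+\eps)$-approximate tree in time $\widetilde O(m)$, where $m$ is the number of edges. To our knowledge, no ratio below 2 was previously achievable in nearly linear time, and the known algorithms with ratio $\ln 4+\eps\approx 1.39$ take time $n^{2^{\Omega(1/\eps)}}$ on $n$-vertex graphs. The main step runs Young's multiplicative increments on a packing linear program that has a variable for every small tree, without building the program.
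\end{abstract}

\section{Introduction}

Steiner tree asks for the cheapest way to connect a given set of terminals in a graph. It is one of the original NP-hard problems, and it is the basic model of network design, with uses in circuit layout, multicast routing and phylogeny.

Its approximation algorithms fall into two groups. The spanning-tree heuristic has ratio 2, and has run in nearly linear time since 1988~\cite{Mehlhorn}. A long series of algorithms has lowered the ratio to $\ln 4+\eps$~\cite{Zel,RZ,BGRS,GORZ,TZ}, but these search through small sets of terminals, and the degree of their running time grows as the ratio falls. This leaves open whether a nearly linear-time algorithm can beat the factor 2.

\paragraph{Results.}
We show that it can, and that it can match the best polynomial-time ratio that we know of. Thm.~\ref{thm:steiner} gives a randomized $(\ln 4+\eps)$-approximation algorithm running in time
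\[
2^{2^{O(1/\eps)}}\, m\log^{O(1)} n
\]
on graphs with $n$ vertices, $m$ edges, arbitrary non-negative costs, and any number of terminals. The exponent of the logarithm is an absolute constant. The dependence on $\eps$ makes the algorithm impractical as it stands.

The main tool is Thm.~\ref{thm:pack}. Given a small tree with a length bound on each edge, it finds, in nearly linear time, many disjoint copies of that tree in the shortest-path metric of the graph. Their number is within a logarithmic factor of the maximum, and their cost exceeds the total length bound by a factor of at most $1+O(\eps)$.

\paragraph{Definitions.}
The input is a connected undirected graph $G=(V,E)$ with edge costs, and a set $R\subseteq V$ of at least two \emph{terminals}. Let $\opt$ be the minimum cost of a tree that contains $R$, and let $\dist$ denote shortest-path distance. Throughout, $\eps\in(0,1/10)$, and arithmetic operations take unit time.

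A \emph{template} is a rooted tree whose root has one child and whose other non-leaf nodes have two children each. Its root is numbered $0$ and its leaves $1,\ldots,s$. We always have $1\le s<r$ for a parameter $r$, so there are fewer than $2r$ nodes. A \emph{placement} is any map $\varphi$ from the nodes of a template to $V$. A \emph{link} is a pair of vertices (possibly equal) together with a cost that is at least their distance. A \emph{copy} is a placement together with a link $\{\varphi(x),\varphi(y)\}$ for each template edge $xy$. Its cost is the total cost of these links.

\paragraph{Techniques.}
The key idea comes from Young's nearly linear-work algorithms for packing, covering and facility location~\cite{Young14}, which build on~\cite{LN,Young01}. His parallel algorithms multiply all currently useful variables by one common factor. Within a phase the useful set only shrinks, so the number of increments is logarithmic in the number of variables. He also shows that such algorithms can be driven by estimates of the constraint values, and can be emulated on a linear program (LP) that is too large to write down.

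We use all three observations on an LP with up to $n^{2r}$ variables, one per placement. The useful variables always have equal values, so an increment only needs to count placements. These counts can be estimated by shortest-path computations from random sets of sources, as in Cohen's size estimation~\cite{Cohen}. The LP solution stays implicit: we learn only the distribution of each template node separately. To recover whole trees, we couple the distributions of adjacent nodes by approximate transshipment, and sample from the couplings.

The outer loop is the local search of Traub and Zenklusen~\cite{TZ}, which uses the witness trees of Byrka, Grandoni, Rothvo{\ss} and Sanit\`a~\cite{BGRS}. The constant $\ln 4$ is theirs. That search adds one small tree at a time. We add a large batch at once, so we need the savings of the trees to add up. A form of color coding~\cite{AYZ}, applied to the clusters of Kruskal's algorithm, turns this requirement into the disjointness constraints of the packing LP. For fixed $\eps$, polylogarithmically many batches then suffice.

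\paragraph{Other related work.}
Zelikovsky was the first to beat 2, with ratio $11/6$~\cite{Zel}. His faster version~\cite{ZelFast} still takes time $\Omega(|R|\,m)$. Robins and Zelikovsky achieve $1.55$~\cite{RZ}. The algorithms with ratio $\ln 4+\eps$~\cite{BGRS,GORZ,TZ} consider all sets of up to $2^{\Theta(1/\eps)}$ terminals. Ratios below $96/95$ are NP-hard~\cite{CC}.

\smallskip
Planar graphs admit an approximation scheme running in time $O(n\log n)$~\cite{BKM}. When a metric is given by a distance oracle, Chen, Khanna and Tan~\cite{CKT} estimate the \emph{cost} within a factor below 2 using sublinearly many queries. They also treat the levels of the minimum spanning tree as covering problems.

\smallskip
Young's methods have been adapted to other implicit LPs, notably the Held--Karp relaxation, both sequentially~\cite{CQ} and in parallel~\cite{KWY}.

\paragraph{Future work.}
Can the dependence on $\eps$ be made singly exponential? Is there a deterministic version, or one with polylogarithmic depth and nearly linear work? Our outer loop has few rounds, but our implementation of a round uses exact distances and dynamic trees.

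\section{Implicit Tree Packing}\label{sec:pack}

\paragraph{The packing problem.}
In this section, edge costs are positive integers bounded by $n^{O(1)}$. Let $\eta=\eps/(20r)$, and assume $n\ge 1/\eta$. An instance consists of
\begin{itemize}\setlength{\itemsep}{0in}
\item a template, with a \emph{radius} $d_f\ge 0$ for each edge $f$, where $B=\sum_f d_f$ satisfies $1\le B\le n^{O(1)}$;
\item sets $X_0,X_1,\ldots,X_s\subseteq V$; and
\item for each leaf $i\ge 1$, a partition of $X_i$ into \emph{slots}.
\end{itemize}
Slots of different leaves are regarded as different. A placement $\varphi$ is \emph{allowed} if $\varphi(i)\in X_i$ for $0\le i\le s$. It then \emph{uses} one slot of each leaf $i$, the one containing $\varphi(i)$. It is \emph{valid} if, in addition, $\dist(\varphi(x),\varphi(y))\le d_{xy}$ for every template edge $xy$. Allowed placements are \emph{disjoint} if no two use the same slot. Let $\nu$ be the maximum number of disjoint valid placements.

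\begin{theorem}\label{thm:pack}
There is a randomized algorithm, running in time $\poly(r/\eps)\,m\log^{O(1)}n$, that returns at most $n$ copies such that

\noindent (i) their placements are allowed and disjoint, and each costs at most $(1+2\eps)B$;

\noindent (ii) their expected number is $\Omega\big(\eps^2\nu/(r^3\log n)\big)$.
\end{theorem}

We prove this using Alg.~\ref{alg:pack}. Consider the LP with a variable for each valid placement, in which the variables that use any one slot may sum to at most a constant. The algorithm starts with tiny variables and doubles them repeatedly. When a slot fills up, it is \emph{closed}, and the variables that use it stop growing.

Call a valid placement \emph{open} if none of its slots is closed. All open placements have the same value $\theta$, so the algorithm stores only $\theta$ and the closed slots. Let $Z_x(v)$ be the number of open placements with $\varphi(x)=v$. For a slot $a$ of leaf $i$, let $Z_a=\sum_{v\in a}Z_i(v)$. Hats denote estimates.

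\begin{algorithm}[t]
\caption{Packing copies of a template\label{alg:pack}}
\begin{algorithmic}[1]
\Function{Pack}{template, radii $d$, sets $X_i$, slots}
\For{$\theta=n^{-2r},\,2n^{-2r},\,4n^{-2r},\ldots$, through the first value $\ge 2$}
\State Compute $\widehat Z_x(v)$ for all $x,v$ (Lemma~\ref{lem:count}). \Comment{one \emph{stage}}
\State Close each slot $a$ with $\theta\widehat Z_a\ge 1$.
\EndFor
\State Choose the stage that closed the most slots, and take its estimates.
\State If some $\widehat Z_x$ is identically zero, {\bf return} no copies.
\State\label{line:norm} Scale each $\widehat Z_x$ to a probability distribution $\widehat\pi_x$ on $V$, and round its entries up or down to multiples of $n^{-3}$, keeping the sum 1.
\State For each template edge $xy$, compute a plan from $\widehat\pi_x$ to $\widehat\pi_y$ (Section~\ref{sec:round}).
\State Let $p$ be the maximum of $\widehat\pi_i(a)$ over all leaves $i$ and their slots $a$.
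\State Draw $q=\lceil\eps/(4rp)\rceil$ independent samples from the plans.
\State\label{line:filter} {\bf return} the samples that cost at most $(1+2\eps)B$ and share no slot with an earlier sample.
\EndFunction
\end{algorithmic}
\end{algorithm}

\subsection{Emulating the increments}

The estimates are built from sums over balls. The next lemma is a variant of~\cite{Cohen}. Its proof is in the appendix.

\begin{lemma}\label{lem:ball}
Given $d\ge 0$, $\zeta\in(0,1)$, and weights $g(u)\in\{0\}\cup[1/2,\,2n^{2r}]$, one can estimate $\sum_{u:\dist(u,v)\le d}g(u)$ for every $v\in V$ within a factor of $1\pm\zeta$, with probability at least $1-n^{-5}$, using $O(r\log^2(n)/\zeta^2)$ runs of Dijkstra's algorithm.
\end{lemma}

\begin{lemma}\label{lem:count}
For any set of closed slots, one can compute estimates $\widehat Z_x(v)$ in time $\poly(r/\eps)\,m\log^3 n$ that, with probability at least $1-n^{-3}$, are all within a factor of $1\pm\eta/4$ of $Z_x(v)$. In every outcome, $\widehat Z_i$ is zero outside $X_i$ and on closed slots.
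\end{lemma}
\begin{proof}
For the root or a leaf $i$, let $\chi_i(u)$ be 1 if $u$ is in $X_i$ and not in a closed slot of $i$, and 0 otherwise. For other nodes $x$, let $\chi_x\equiv 1$. For adjacent nodes $x$ and $y$, define
\[
M_{x\to y}(v)=\sum_{u:\,\dist(u,v)\le d_{xy}}\ \chi_x(u)\prod_{z\sim x,\ z\ne y}M_{z\to x}(u).
\]
By induction, this counts the ways to place the nodes on $x$'s side of the edge $xy$, obeying all radii and indicators, given that $\varphi(y)=v$. Hence
\[
Z_x(v)=\chi_x(v)\prod_{z\sim x}M_{z\to x}(v).
\]
Evaluate these fewer than $4r$ functions $M_{x\to y}$ in order of dependence, each by Lemma~\ref{lem:ball} with $\zeta=\eta/(16r)$. Non-negative sums preserve relative error, and products multiply the error factors. Each expression involves at most one estimated sum per template edge, so its error factor lies between $(1-\zeta)^{2r}\ge1-\eta/4$ and $(1+\zeta)^{2r}\le1+\eta/4$. In particular, each weight passed to Lemma~\ref{lem:ball} is within a factor of 2 of an integer in $[0,n^{2r}]$, as that lemma requires.
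\end{proof}

There are $J\le 2r\log_2 n+3$ stages. So, with probability at least $1/2$, the estimates in every stage are accurate in the sense of Lemma~\ref{lem:count}.

\begin{lemma}\label{lem:spread}
Suppose that $\nu\ge1$ and all estimates are accurate. Then some placement is open at the start of the chosen stage, and a uniformly random such placement uses any given slot with probability at most $8rJ/\nu$.
\end{lemma}
\begin{proof}
We use only that $Z_a/2\le\widehat Z_a\le 2Z_a$.

At the start of each stage, every slot has $\theta Z_a\le4$. In the first stage this holds because there are at most $n^{2r}$ placements. In a later stage, either $a$ is closed and $Z_a=0$, or $a$ had $(\theta/2)\widehat Z_a<1$ in the previous stage. In the second case the bound follows because $Z_a$ never increases.

In the last stage $\theta\ge2$, so every slot with $Z_a\ge1$ is closed. Thus each valid placement ends with a closed slot. Since $\nu$ of these placements are disjoint, at least $\nu$ slots are closed in total, and the chosen stage closes at least $\nu/J$.

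Let $Z$ be the number of open placements at the start of that stage. Each slot that it closes has $\theta Z_a\ge1/2$, and each placement uses fewer than $r$ slots. So $r\theta Z\ge\sum_a\theta Z_a\ge\nu/(2J)$. With $\theta Z_a\le 4$, this gives $Z_a/Z\le 8rJ/\nu$.
\end{proof}

\subsection{Rounding}\label{sec:round}

Form $G^+$ from $G$ by adding one vertex, joined to all others by edges of cost $\lceil B\rceil$. Then $G^+$ has diameter at most $4B$, and a path through the new vertex has length at least $2B$.

A \emph{plan} from a distribution $\pi$ to a distribution $\pi'$ on $V$ is a probability distribution over paths in $G^+$ whose first vertex has distribution $\pi$ and whose last vertex has distribution $\pi'$. Its \emph{cost} is the expected path length. Let $W(\pi,\pi')$ be the minimum cost. This is the earth-mover distance. It obeys the triangle inequality, and is at most $4B$ times the total-variation distance.

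We use two published results.
\begin{itemize}\setlength{\itemsep}{0in}
\item \emph{Transshipment}~\cite{Li,ASZ,RGHZL}. In a connected undirected graph with polynomially bounded positive integer costs, given polynomially bounded integer supplies and demands of equal total, one can find an (uncapacitated) flow that meets them, at cost at most $1+\eta$ times the minimum, in time $m\poly(\log(n)/\eta)$. The algorithm in~\cite{RGHZL} is deterministic.
\item \emph{Path decomposition}~\cite{ST}. Using dynamic trees, in time $O(m\log n)$ one can cancel the cycles of a flow and split it into $O(m)$ paths, listing the endpoints, amount and length of each path.
\end{itemize}
Apply these to the vector $n^3(\widehat\pi_x-\widehat\pi_y)$ in $G^+$. At each $v$, put mass $\min(\widehat\pi_x(v),\widehat\pi_y(v))$ on the empty path. The result is a plan from $\widehat\pi_x$ to $\widehat\pi_y$, listed in $O(m)$ space, of cost at most $(1+\eta)W(\widehat\pi_x,\widehat\pi_y)$.

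To draw a \emph{sample}, first draw $\varphi(0)$ from $\widehat\pi_0$. Then process each template edge $xy$ from the root down. Draw a path from its plan, conditioned on starting at $\varphi(x)$. Let $\varphi(y)$ be the last vertex of the path, and let the cost of the edge be the length of the path. By induction, each $\varphi(x)$ has distribution $\widehat\pi_x$. So the expected cost of the sample is the sum of the costs of the plans.

\begin{lemma}\label{lem:round}
Under the assumptions of Lemma~\ref{lem:spread}, (i) $p\le 24rJ/\nu$, and (ii) the expected cost of a sample is at most $(1+\eps)B$.
\end{lemma}
\begin{proof}
Let $\varphi^*$ be uniformly random among the placements open at the start of the chosen stage, and let $\pi_x$ be the distribution of $\varphi^*(x)$. Before the rounding in line~\ref{line:norm}, each $\widehat\pi_x(v)$ is within a factor of $1\pm\eta$ of $\pi_x(v)$. The rounding changes the entries by at most $n^{-2}\le\eta$ in total.

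(i) Let $p^*$ be the maximum probability that $\varphi^*$ uses a given slot. A leaf has at most $n$ slots, so $p^*\ge1/n$. Hence $p\le(1+\eta)p^*+n^{-2}\le3p^*$. Now apply Lemma~\ref{lem:spread}.

(ii) The total-variation distance between $\pi_x$ and $\widehat\pi_x$ is at most $\eta$. Since $\varphi^*$ is valid, $W(\pi_x,\pi_y)\le d_{xy}$ for each template edge. So $W(\widehat\pi_x,\widehat\pi_y)\le d_{xy}+8\eta B$. Summing over the edges, the expected cost is at most $(1+\eta)(1+16r\eta)B\le(1+\eps)B$.
\end{proof}

\paragraph{Bounding the output and time.}
Each sample is allowed, because $\widehat\pi_i$ is supported on $X_i$. A sample of cost at most $(1+2\eps)B<2B$ avoids the new vertex of $G^+$, so its edge costs are lengths of paths in $G$, and it is a copy. With line~\ref{line:filter}, this gives Thm.~\ref{thm:pack}~(i).

For part (ii), assume that $\nu\ge1$ and condition on accurate estimates. By Markov's inequality, a sample costs at most $(1+2\eps)B$ with probability at least $\eps/(1+2\eps)\ge\eps/2$. Two samples use the same slot of a given leaf with probability at most $p$. So a sample shares a slot with an earlier one with probability at most $(q-1)rp\le\eps/4$. The expected number of copies returned is therefore at least
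\[
\frac{q\,\eps}{4}\ \ge\ \frac{\eps^2}{16rp}\ =\ \Omega\Big(\frac{\eps^2\nu}{r^3\log n}\Big).
\]
The algorithm applies Lemma~\ref{lem:count} $J$ times and computes fewer than $2r$ plans. Since $p\ge1/n$, it draws at most $n$ samples, each in time $O(r\log n)$. This gives the time bound, and proves Thm.~\ref{thm:pack}. \hfill\qed

\section{Local Search}\label{sec:search}

Alg.~\ref{alg:search} is the local search of~\cite{TZ}, restated so that a round can add many trees. The lemmas here are essentially from~\cite{BGRS,TZ}. We prove them in the appendix, in the form needed for Section~\ref{sec:steiner}.

The state consists of a spanning tree $S$ on the vertex set $R$ and, for each $e\in S$, a walk $P_e$ of links joining the ends of $e$. The edges of $S$ need not be edges of $G$. No walk repeats a link, but different walks may share links. Let $c_f$ be the cost of link $f$ and $k_f$ the number of walks containing it. Links with $k_f=0$ are deleted. With $H(k)=1+\frac12+\cdots+\frac1k$, define
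\[
w_e=\sum_{f\in P_e}\frac{c_f}{k_f},\qquad
w(S)=\sum_{e\in S}w_e=\sum_f c_f,\qquad
\Phi=\sum_f c_f\,H(k_f).
\]

\begin{lemma}\label{lem:witness}
Consider a template with edge costs $c_f\ge0$. There is a spanning tree on its root and leaves, called a \emph{witness tree}, such that $\sum_f c_fH(k_f)\le\ln 4\cdot\sum_f c_f$. Here $k_f$ is the number of witness edges whose ends are joined, in the template, by a path through $f$. Such a tree can be found in time $2^{O(r)}$.
\end{lemma}

We also use Mehlhorn's algorithm~\cite{Mehlhorn}. Given $Y\subseteq V$, in time $O(m+n\log n)$ it finds a minimum spanning tree of $Y$ in the metric $\dist$, and a tree in $G$ that contains $Y$ and costs no more. For $Y=R$, these trees cost at most $2\opt$.

\begin{algorithm}[t]
\caption{Generic local search with batches\label{alg:search}}
\begin{algorithmic}[1]
\Function{Local-Search}{$G$, $R$}
\State Let $S$ be a minimum spanning tree of $R$ in the metric $\dist$. Let each $P_e$ be one link, whose cost is the distance between the ends of $e$.
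\For{each round}
\State Choose a batch $\batch$ of copies with roots and leaves placed on terminals.
\State For each copy, add its links and the edges of its witness tree. Give each new edge $e$ weight 0, and let $P_e$ be its path in the template.
\State Let $S'$ be a minimum spanning tree of the old and new edges, where each old edge $e$ has weight $w_e$.
\State Define $\drop(\batch)=\sum_{e\in S\setminus S'}w_e$. Let $S\gets S'$ and recompute $k$ and $w$.
\EndFor
\State Among all states seen, take one minimizing $w(S)$.
\State {\bf return} Mehlhorn's tree for the set of endpoints of its links.
\EndFunction
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:search}
In Alg.~\ref{alg:search}:

\noindent (i) $w(S)\le\Phi$ always, and $\Phi\le2\opt$ initially;

\noindent (ii) a round decreases $\Phi$ by at least $\drop(\batch)-\ln4\cdot c(\batch)$, where $c(\batch)$ is the total cost of the copies;

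\noindent (iii) the returned tree contains $R$ and costs at most the least value of $w(S)$;

\noindent (iv) given a batch of at most $n$ copies, a round takes time $2^{O(r)}n\log n$.
\end{lemma}

\section{Steiner Tree}\label{sec:steiner}

\begin{theorem}\label{thm:steiner}
For Steiner tree there is a randomized algorithm, running in time $2^{2^{O(1/\eps)}}m\log^{O(1)}n$, that returns a tree containing $R$ whose cost is at most $(\ln4+\eps)\opt$ with probability at least $1-1/n$.
\end{theorem}

It suffices to obtain ratio $\ln4+O(\eps)$ and then rescale $\eps$. Fix $r=2^{\lceil1/\eps\rceil}$.

\paragraph{Reducing to small integer costs.}
Let $M\in[\opt,2\opt]$ be the cost of Mehlhorn's tree for $R$. If $M=0$, return that tree. Otherwise delete the edges that cost more than $M$, and keep the component containing $R$. Replace each cost $c$ by $\lfloor c/\delta\rfloor+1$, where $\delta=\eps M/(2n)$. Measured in units of $\delta$, no tree gets cheaper, and the optimum grows by at most $n\delta\le\eps\opt$.

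So we may assume that costs are positive integers of size $O(n/\eps)$. We may also assume $n\ge20r/\eps$, since smaller instances can be solved by trying all vertex subsets. The assumptions of Section~\ref{sec:pack} then hold. Let $\Phi_0\le n^{O(1)}$ be the initial value of $\Phi$.

\paragraph{Clusters and patterns.}
For $\tau\ge0$, a \emph{$\tau$-cluster} is a connected component of the forest on $R$ formed by the edges $e\in S$ with $w_e<\tau$. Let $C_\tau(t)$ be the $\tau$-cluster of terminal $t$, and let $\kappa(\tau)$ be the number of $\tau$-clusters. Exactly $\kappa(\tau)-1$ edges have $w_e\ge\tau$, so
\begin{equation}\label{eq:integral}
w(S)=\int_0^\infty(\kappa(\tau)-1)\,d\tau.
\end{equation}

A \emph{pattern} is a template with a radius $d_f$ for each edge and \emph{thresholds} $\tau_1\ge\cdots\ge\tau_s\ge0$ for its leaves. Its \emph{budget} is $B=\sum_fd_f$ and its \emph{value} is $A=\sum_i\tau_i$. We require that
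\begin{equation}\label{eq:pattern}
B\ge1\qquad\text{and}\qquad \ln4\cdot B\le(1-4\eps)A.
\end{equation}
We also require that, for some power of two $\mu\in[\eps/(2r),\Phi_0]$, all radii and thresholds are multiples of $\mu$ in $[0,3r\mu/\eps]$. There are $r^{O(r)}$ templates and $O(\log n)$ choices of $\mu$, so the number of patterns is $Q\le(r/\eps)^{O(r)}\log n$.

Our algorithm is Alg.~\ref{alg:search}, with each batch chosen by Alg.~\ref{alg:batch}. The marks ensure that each copy saves the full value $A$, whatever else is in the batch.

\begin{algorithm}[t]
\caption{Choosing a batch for Alg.~\ref{alg:search}\label{alg:batch}}
\begin{algorithmic}[1]
\Function{Batch}{$S$, $w$}
\State Choose a pattern uniformly at random.
\State For each leaf $j$ and each $\tau_j$-cluster, independently \emph{$j$-mark} the cluster with probability $1/2$.
\For{$i=0,1,\ldots,s$}
\State Let $X_i$ be the set of terminals $t$ such that
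\State \quad (a) for each leaf $j>i$, the cluster $C_{\tau_j}(t)$ is not $j$-marked, and
\State \quad (b) if $i\ge1$, the cluster $C_{\tau_i}(t)$ is $i$-marked.
\EndFor
\State For $i\ge1$, partition $X_i$ into slots according to the $\tau_i$-clusters.
\State {\bf return} the copies found by Alg.~\ref{alg:pack} for this instance.
\EndFunction
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:gain}
In every outcome, the round decreases $\Phi$ by at least $2\eps A\,|\batch|$.
\end{lemma}
\begin{proof}
We first show that $\drop(\batch)\ge A\,|\batch|$. Fix $\tau>0$. For each copy $\varphi\in\batch$ and each leaf $j$ with $\tau_j\ge\tau$, say that the pair $(\varphi,j)$ \emph{claims} the cluster $C_\tau(\varphi(j))$.

Consider such a pair, and any other pair $(\varphi',i)$ with $\varphi'\in\batch$ and $0\le i\le j$. Then $\varphi(j)$ and $\varphi'(i)$ lie in different $\tau_j$-clusters. If $i=j$, this holds because the copies are disjoint. If $i<j$, it holds because the $\tau_j$-cluster of $\varphi(j)$ is $j$-marked and that of $\varphi'(i)$ is not. Since $\tau\le\tau_j$, the two terminals also lie in different $\tau$-clusters. So no cluster is claimed twice, and no claimed cluster contains the root of any copy.

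The new edges join each claimed cluster to the root of its copy, and hence to an unclaimed cluster. Let $\kappa'(\tau)$ be the number of components formed by all old and new edges of weight less than $\tau$. Each such component contains an unclaimed cluster, so
\[
\kappa(\tau)-\kappa'(\tau)\ \ge\ |\batch|\cdot\big|\{j:\tau_j\ge\tau\}\big|.
\]
Since $S'$ is a minimum spanning tree, its weight is $\int_0^\infty(\kappa'(\tau)-1)\,d\tau$. Its weight also equals $w(S)-\drop(\batch)$. Integrating the last inequality and using~\eqref{eq:integral} gives $\drop(\batch)\ge A\,|\batch|$.

By Thm.~\ref{thm:pack}~(i) and~\eqref{eq:pattern},
\[
\ln4\cdot c(\batch)\le(1+2\eps)(1-4\eps)A\,|\batch|\le(1-2\eps)A\,|\batch|.
\]
Now apply Lemma~\ref{lem:search}~(ii).
\end{proof}

Next we show that large batches exist as long as the current solution is expensive. Define
\[
\rho=\frac{1+\eps}{1-8\eps}\,\ln4+\eps=\ln4+O(\eps).
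\]
We use the theorem of Borchers and Du~\cite{BD}. It gives a collection of trees in the metric $\dist$, each containing at most $r$ terminals, whose terminal sets form a connected hypergraph on $R$, and whose total cost is at most $(1+1/\lfloor\log_2r\rfloor)\opt\le(1+\eps)\opt$.

\begin{lemma}\label{lem:supply}
Suppose that $w(S)>\rho\,\opt$. Then the instance built by Alg.~\ref{alg:batch} satisfies $\E[A\nu]\ge\eps\,2^{-r^2}\opt/(2Q)$.
\end{lemma}
\begin{proof}
\emph{Ordering the terminals.}
Start a list with any terminal. Repeatedly take a Borchers--Du tree that contains both listed and unlisted terminals. Call one of its listed terminals its \emph{root}, call its unlisted terminals \emph{new}, and append the new terminals to the list. Every terminal but the first is new in exactly one tree, and comes after that tree's root.

Turn each tree taken into a placement $K$ of a template, with node 0 on the root and the leaves on the new terminals. To do so, delete the branches that contain no new terminal, add zero-length edges to make the root a pendant node, the new terminals leaves and the branching binary, and shortcut the non-root nodes with one child. Let $c(K)$ be the sum of the distances along the template edges. Then $\sum_Kc(K)\le(1+\eps)\opt$, and each $c(K)\ge1$.

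\smallskip
\emph{Assigning values.}
For each terminal $t$ but the first, let $h(t)$ be the minimum, over earlier terminals $t'$, of the largest weight on the path from $t$ to $t'$ in $S$. Then $t$ is the earliest terminal in $C_\tau(t)$ if and only if $\tau\le h(t)$. So exactly $\kappa(\tau)-1$ of these terminals have $h(t)\ge\tau$, and~\eqref{eq:integral} gives $\sum_th(t)=w(S)$. Let $h(K)$ be the sum of $h(t)$ over the new terminals of $K$. Thus $\sum_Kh(K)=w(S)$.

Call $K$ \emph{good} if $\ln4\cdot c(K)\le(1-8\eps)h(K)$. The placements that are not good have total value at most $(\rho-\eps)\opt$. So the good ones have total value at least $\eps\opt$.

\smallskip
\emph{Rounding to patterns.}
Let $K$ be good, with root $t_0$. Number its new terminals so that $h(t_1)\ge\cdots\ge h(t_s)$. We have $1\le c(K)\le h(K)\le w(S)\le\Phi_0$, because $\Phi$ never increases (Lemma~\ref{lem:gain}). Let $\mu$ be the power of two with $\mu\le\eps h(K)/r<2\mu$. Round each $h(t_i)$ down to a multiple $\tau_i$ of $\mu$, and the length of each template edge up to a multiple $d_f$ of $\mu$. These numbers are at most $h(K)+\mu\le3r\mu/\eps$. Their sums satisfy
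\[
A\ge(1-\eps)h(K)\qquad\text{and}\qquad 1\le B\le c(K)+2\eps h(K).
\]
Since $2\ln4<3$, we get $\ln4\cdot B\le(1-5\eps)h(K)\le(1-4\eps)A$. So this is a pattern, which we call the pattern of $K$.

\smallskip
\emph{Surviving the marks.}
Suppose that Alg.~\ref{alg:batch} chooses the pattern of $K$. Then $K$ obeys the radii. It is therefore valid if, for each leaf $j$, the cluster $C_{\tau_j}(t_j)$ is $j$-marked and the clusters $C_{\tau_j}(t_i)$ for $0\le i<j$ are not.

These conditions are consistent. Indeed, $t_j$ is earliest in $C_{\tau_j}(t_j)$, so that cluster does not contain the earlier terminal $t_0$. For $1\le i<j$, we have $\tau_j\le\tau_i\le h(t_i)$, so $t_i$ is earliest in its own $\tau_j$-cluster, which therefore differs from that of $t_j$. The conditions fix at most $r^2$ independent coins, so $K$ is valid with probability at least $2^{-r^2}$.

Finally, valid good placements with the same pattern are disjoint. This is because their terminals at leaf $i$ are distinct, and each is earliest in its $\tau_i$-cluster. So $A\nu$ is at least the sum of $(1-\eps)h(K)$ over the good $K$ that have the chosen pattern and are valid. Taking expectations,
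\[
\E[A\nu]\ \ge\ \frac{2^{-r^2}}{Q}\,(1-\eps)\sum_{K\text{ good}}h(K)\ \ge\ \frac{\eps\,2^{-r^2}}{2Q}\,\opt.\qedhere
\]
\end{proof}

\paragraph{Bounding the cost and time.}
Call a round \emph{bad} if it starts with $w(S)>\rho\,\opt$. By Lemma~\ref{lem:gain}, Thm.~\ref{thm:pack}~(ii) and Lemma~\ref{lem:supply}, a bad round decreases $\Phi$ in expectation by at least $\opt/\Lambda$, for an integer
\[
\Lambda=O\big(Q\,2^{r^2}r^3\log(n)/\eps^4\big)\le2^{O(r^2)}\log^2n.
\]
No round increases $\Phi$, and $0\le\Phi\le2\opt$. So, starting from any reachable state, the expected number of bad rounds is at most $2\Lambda$, and the next $4\Lambda$ rounds are all bad with probability at most $1/2$.

Run $4\Lambda\lceil\log_2n\rceil$ rounds. With probability at least $1-1/n$, some round is not bad. In that case, by Lemma~\ref{lem:search}~(iii), the returned tree costs at most $\rho\,\opt$.

The patterns can be listed once, at the start. Building each packing instance takes time $O(rn)$. By Thm.~\ref{thm:pack} and Lemma~\ref{lem:search}~(iv), the total time is $2^{O(r^2)}m\log^{O(1)}n$. Since $r=2^{\lceil1/\eps\rceil}$, Thm.~\ref{thm:steiner} follows. \hfill\qed

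\section{Appendix}

\subsection{Implicit tree packing}

\reminder{lem:ball}{For weights $g(u)\in\{0\}\cup[1/2,\,2n^{2r}]$, all sums $\sigma(v)=\sum_{u:\dist(u,v)\le d}g(u)$ can be estimated within a factor of $1\pm\zeta$, with probability at least $1-n^{-5}$, using $O(r\log^2(n)/\zeta^2)$ runs of Dijkstra's algorithm.}
\begin{proof}
For each power of two $\lambda\in[n^{-2r-1}/4,\,2]$, do $O(\log(n)/\zeta^2)$ independent trials. In a trial, select each $u$ independently with probability $1-e^{-\lambda g(u)}$. Then run Dijkstra's algorithm once, with all selected vertices as sources.

Vertex $v$ has no selected vertex within distance $d$ with probability $b=e^{-\lambda\sigma(v)}$. Let $\widehat b$ be the observed frequency of this event. By Hoeffding's inequality, with probability at least $1-n^{-5}$, we have $|\widehat b-b|\le\zeta/100$ for all $v$ and $\lambda$. For each $v$, take any $\lambda$ with $\widehat b\in[0.35,0.62]$ and output $-\ln(\widehat b)/\lambda$. If there is no such $\lambda$, output 0.

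If $\sigma(v)=0$, then $\widehat b=1$ for every $\lambda$, and the output is correct. Otherwise $\sigma(v)\in[1/2,\,2n^{2r+1}]$, so some $\lambda$ has $\lambda\sigma(v)\in[1/2,1]$, and that $\lambda$ qualifies. For any qualifying $\lambda$ we have $b\in[0.34,0.63]$. Hence $|\ln\widehat b-\ln b|\le0.03\,\zeta$ and $-\ln b\ge0.46$, so the relative error is less than $\zeta$.
\end{proof}

\subsection{Local search}

\reminder{lem:witness}{Every template has a witness tree with $\sum_fc_fH(k_f)\le\ln4\cdot\sum_fc_f$, and one can be found in time $2^{O(r)}$.}
\begin{proof}
Let each node with two children \emph{pick} one of its two child edges, uniformly and independently. Let $\leaf(x)$ be the leaf reached from $x$ by following picked edges downward, and let $\leaf(0)=0$. For each unpicked edge $xy$, including the edge at the root, create the witness edge $\{\leaf(x),\leaf(y)\}$. The witness edges are what remains after contracting the picked edges, so they form a spanning tree on the root and leaves.

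An unpicked edge has $k_f=1$. Suppose that $f$ is picked by node $x$, and let $f'$ be the edge above $x$. The witness paths through $f$ are those through $f'$, together with the one for the other child edge of $x$. So $k_f=1+k_{f'}$. Hence, for $j\ge1$, having $k_f>j$ requires that $f$ and the next $j-1$ edges above it are all picked. This has probability at most $2^{-j}$. Therefore
\[
\E[H(k_f)]=\sum_{j\ge0}\frac{\Pr[k_f>j]}{j+1}\le\sum_{j\ge0}\frac{2^{-j}}{j+1}=\ln4.
\]
So the best of the fewer than $2^r$ outcomes meets the bound, and we can try them all.
\end{proof}

\reminder{lem:search}{In Alg.~\ref{alg:search}, (i) $w(S)\le\Phi$ always, and $\Phi\le2\opt$ initially; (ii) a round decreases $\Phi$ by at least $\drop(\batch)-\ln4\cdot c(\batch)$; (iii) the returned tree contains $R$ and costs at most the least value of $w(S)$; (iv) given at most $n$ copies, a round takes time $2^{O(r)}n\log n$.}
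\begin{proof}
(i) Every link has $H(k_f)\ge1$. Initially every $k_f=1$, so $\Phi$ is the cost of the minimum spanning tree of $R$.

\smallskip\noindent
(ii) The new walks use only new links. By Lemma~\ref{lem:witness}, the new links contribute at most $\ln4\cdot c(\batch)$ to $\Phi$, and omitting new edges from $S'$ only lowers this contribution. Suppose that an old link $f$ loses $j_f$ of its $k_f$ walks. Then its contribution falls by
\[
c_f\big(H(k_f)-H(k_f-j_f)\big)\ \ge\ c_f\,j_f/k_f.
\]
Summed over the old links, the right side is $\sum_{e\in S\setminus S'}w_e=\drop(\batch)$.

\smallskip\noindent
(iii) Let $Y$ be the set of endpoints of the links. Every link lies on some walk $P_e$, and $S$ spans $R$. So $Y\supseteq R$, and the links connect $Y$ at total cost $w(S)$. A minimum spanning tree of $Y$ in the metric $\dist$ costs no more, and neither does Mehlhorn's tree.

\smallskip\noindent
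(iv) Each walk has fewer than $2r$ links, so the state has size $O(rn)$. A round finds at most $n$ witness trees, and one minimum spanning tree of a graph with $O(rn)$ edges.
\end{proof}

\end{document}
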